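\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\def\co{\colon\thinspace}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{\bf Genus two surface groups in\\ higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We show that every lattice in a simple Lie group of real rank $\ge 2$,
with six possible exceptions for the Lie algebra, contains the
fundamental group of the closed surface of genus two. For these groups
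this answers a question of Belolipetsky and Weinberger on surfaces of
bounded genus in congruence coverings.
\end{abstract}

\section{Introduction}
Many lattices in semisimple Lie groups are now known to contain closed
surface groups. Much less is known about how small the genus of such a
surface can be, and about what happens to it in finite coverings.

J.~Kahn and V.~Markovic~\cite{KM} found surface groups in all cocompact
lattices of $\mathrm{PSL}_2(\C)$. Their method was extended to the other
groups of rank one in~\cite{Ham, KR}, and to many groups of higher rank,
including the complex ones, by J.~Kahn, F.~Labourie and
S.~Mozes~\cite{KLM}. There are also arithmetic constructions, see
\cite{Aud} and the references there. None of these gives a bound on the
genus that survives passing to subgroups of finite index. For closed real
hyperbolic manifolds no such bound exists: M.~Belolipetsky~\cite{Bel}
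proved that the genus of a $\pi_1$-injective surface is at least
exponential in the systole.

Higher rank is different. D.~Long and A.~Reid~\cite{LR}, and later
P.~Hillen~\cite{Hil}, exhibited special sequences of higher rank lattices
whose systoles tend to infinity and which contain surface groups of a
fixed genus. M.~Belolipetsky and S.~Weinberger
asked~\cite[Question 6.1]{BW} whether the congruence coverings of a
higher rank arithmetic manifold contain $\pi_1$-injective surfaces of
bounded genus $>1$. The best result so far is that of the recent
preprint~\cite{Gen}: every cocompact lattice in $\mathrm{PSL}_n(\R)$,
$n>3$, contains an Anosov surface group of genus two. We prove the
following.

\begin{thm}\label{main thm}
Let $\mathcal G$ be a connected semisimple linear Lie group without
compact factors. Suppose that some simple factor of $\mathcal G$ has real
rank $\ge 2$ and restricted root system different from $A_2$ and $G_2$.
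Then every irreducible lattice in $\mathcal G$ contains an undistorted
subgroup isomorphic to the fundamental group of the closed orientable
surface of genus two.
\end{thm}

The lattice need not be cocompact, and any factor of real rank $\ge 3$
satisfies the hypothesis. Since the theorem applies to every subgroup of
finite index, the question of Belolipetsky and Weinberger has a positive
answer for these groups, with the smallest possible genus, and for all
finite coverings.

The theorem leaves out six simple groups of higher rank, up to local
isomorphism: $\mathrm{SL}_3(\R)$, $\mathrm{SL}_3(\C)$,
$\mathrm{SL}_3(\mathbb H)$, $E_{6(-26)}$, and the split and complex forms
of $G_2$. We prove nothing about them, or about products whose factors
all have rank one or belong to this list.

The idea of the proof comes from I.~Belegradek's construction of surface
groups with accidental parabolics in $\mathrm{PU}(2,1)$~\cite{Beg}. He
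takes two free groups that share a boundary element, a horizontal
translation of the Heisenberg group, and moves one of them far away by a
vertical translation, which commutes with that element. The vertical
translation only has to be large, and this makes the idea usable in a
lattice. We replace the Heisenberg group by a maximal torus, take a pair
of pants group in the lattice, and double it using large ``vertical''
elements of the lattice that centralize its boundary elements.

We prove faithfulness by showing that certain sums of products of matrix
entries do not cancel. In a model situation in $\mathrm{SO}(3,2)$ all the
terms are positive. In a complex or unitary group they are only
approximately positive, and the errors can accumulate. Kahn and Markovic
met a similar problem, and solved it by using exponential mixing and by
gluing pants with a shear. We borrow both devices. However, we cannot
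prescribe a nonzero shear, since we have too little control over the
centralizers. Instead we place the torus obliquely with respect to the
pants, and this has the effect of a shear by $\log 2$.

Bending a given surface group by integral points of a centralizer is a
known tool, used for example in~\cite{Aud}. Combination theorems for
Anosov subgroups appear in~\cite{DK, DT}; we do not need them.

\section{Vertical and horizontal directions in a torus}
\label{sec: vh}
Let $\K$ be $\R$, $\C$ or $\mathbb H$, and let $e_1,\dots,e_n$ be the
usual basis of the right vector space $\K^n$. We call
$G\subset\mathrm{GL}_n(\K)$ {\it standard} if it is the identity
component of one of the groups
\[\mathrm{SL}_n(\K),\ \mathrm{SO}_n(\C),\ \mathrm{SO}^*(2n)
\quad (n\ge 5),\]
\[\mathrm{SO}(p,q),\ \mathrm{SU}(p,q),\ \mathrm{Sp}(p,q)
\quad (p\ge 3,\ q\ge 2).\]
Consider the real symmetric form of signature $(3,2)$ on the span of
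$e_1,\dots,e_5$ whose nonzero coefficients are
$\langle e_1,e_5\rangle=\langle e_2,e_4\rangle=-1$ and
$\langle e_3,e_3\rangle=1$. If $G$ is defined by a form, we take that
form to be the orthogonal sum of this one (multiplied by $i$ in the case
of $\mathrm{SO}^*(2n)$) and a form in the remaining variables. Thus $G$
contains $\mathrm{SO}_0(3,2)$, acting on the first five coordinates. The
{\it horizontal} and {\it vertical} directions are the commuting elements
\[H=\diag(1,0,0,0,-1,0,\dots,0),\qquad V=\diag(0,1,0,-1,0,0,\dots,0)\]
of the Lie algebra of $G$. Put $a_s=\exp(sH)$. Let $L$ be the centralizer
of $H$ in $G$ and let $\fl$ be its Lie algebra. Fix a Cartan subalgebra
$\fc\subset\fl$ containing $H$ and $V$. The abelian group $\exp\fc$
preserves each of the lines spanned by $e_1,e_2,e_4,e_5$, and the span
$W$ of the other basis vectors.

The vector $e_0=e_2+\sqrt3\,e_3+e_4$ satisfies
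$\langle e_0,e_0\rangle=1$. We embed $\mathrm{PSL}_2(\R)$ in $G$ by
letting it act on the vectors
\[x^2e_1+\sqrt2\,xy\,e_0+y^2e_5\]
through its linear action on $(x,y)$, and trivially on the orthogonal
complement of $e_1,e_0,e_5$ in the first five coordinates and on
$e_6,\dots,e_n$. Then $a_s$ corresponds to $\diag(e^{s/2},e^{-s/2})$. Put
\[S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad
u_+=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
u_-=\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad \omega=Su_+.\]
In $G$ we have $S^2=\omega^3=1$, $S\omega^2=u_-$,
$Su_\pm^{-1}=u_\mp S$ and $\Ad(S)H=-H$.

Let $I_+=\{1,2,5\}$ and $I_-=\{1,4,5\}$. We write $m$ for the middle
index of either set. An $n\times n$ matrix has two {\it mixed blocks}:
the submatrices with rows in $I_\pm$ and columns in $I_\mp$. We list
their rows in the order $1,m,5$ and their columns in the order $5,m,1$.

\begin{lem}\label{lem: table}
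If $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)
\in\mathrm{SL}_2(\R)$, then both mixed blocks of $AS\in G$ equal
\[Q(a,b,c,d)=\begin{pmatrix}
a^2&\sqrt2\,ab&b^2\\ \sqrt2\,ac&2ad&\sqrt2\,bd\\ c^2&\sqrt2\,cd&d^2
\end{pmatrix}.\]
\end{lem}
\begin{proof}
By definition,
\[ASe_5=a^2e_1+\sqrt2\,ac\,e_0+c^2e_5,\qquad
ASe_1=b^2e_1+\sqrt2\,bd\,e_0+d^2e_5,\]
and $ASe_0=-\sqrt2\,ab\,e_1-(ad+bc)e_0-\sqrt2\,cd\,e_5$. The vector
$e_2+e_0$ is orthogonal to $e_1,e_0,e_5$, so it is fixed. Hence
\[ASe_2=e_2+\sqrt2\,ab\,e_1+(1+ad+bc)e_0+\sqrt2\,cd\,e_5,\]
and $1+ad+bc=2ad$. The same holds with $e_4$ in place of $e_2$.
\end{proof}

We abbreviate $Q(1,\delta,\delta,1)$ to $Q_\delta$. The factor $2$ in its
central entry is the shear mentioned in the introduction.

\section{Products of matrices of almost rank one}
The norm of a matrix over $\K$ is the largest sum of absolute values
along a row. Let $\sigma_1\ge\sigma_2\ge\cdots$ be the singular values
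over $\K$, and let $\gap=\sigma_1/\sigma_2$. The functions $\sigma_1$ and
$\sigma_1\sigma_2$ are submultiplicative.

We identify $q\in\K^\times$ with the scalar matrix $q$; multiplying by it
does not change the gap. Moving $q$ past a matrix conjugates the entries
of that matrix, which affects neither real entries nor absolute values.
So in all estimates below scalar factors can be collected on the left,
even if $\K=\mathbb H$. We use the following version of a standard fact
about proximal maps.

\begin{lem}\label{lem: product}
For each $B\ge1$ there are $\theta_0,C>0$ with the following property.
Let $\xi_j$ be real columns and $\pi_j$ real rows, with norms in
$[1/B,B]$, such that $\pi_j\xi_{j+1}=1$. If
$N_j\in\mathrm{GL}_n(\K)$ and $\|N_j-\xi_j\pi_j\|\le\theta\le\theta_0$,
then for every $b\ge1$
\[N_1\cdots N_b=q(\xi_1\pi_b+\Delta),\qquad
|q|\ge2^{-b},\quad\|\Delta\|\le C\theta,\]
for some $q\in\K$, and $\gap(N_1\cdots N_b)\ge e^b$.
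\end{lem}
\begin{proof}
The first claim is clear for $b=1,2$. Suppose that
$N_2\cdots N_{b-1}=q(\xi_2\pi_{b-1}+\Delta)$ with
$\|\Delta\|\le C\theta\le1$. Then
\[N_1\cdots N_b=q(q'\xi_1\pi_b+\Delta'),\qquad q'=1+\pi_1\Delta\xi_b,\]
where $\|\Delta'\|\le C_1\theta$ and $C_1$ depends only on $B$. Take
$C\ge2C_1$, and then $\theta_0$ so small that $|q'|\ge1/2$. This
completes the induction. Now $\sigma_1(N_1\cdots N_b)\ge c\,2^{-b}$ and
$\sigma_1\sigma_2(N_j)\le C_2\theta$, with $c,C_2$ depending only on $B$
and $n$. So the gap is at least $c^2(4C_2\theta)^{-b}$, which exceeds
$e^b$ if $\theta_0$ is small.
\end{proof}

\section{Main construction}
\label{sec: main}
In sections~\ref{sec: main}--\ref{sec: faith} we fix a simply connected,
absolutely almost simple group $\bG$ over a number field $k$, and an
archimedean place $v$ such that $\bG(k_v)$ is locally isomorphic to a
standard group $G$. Then $\bG(k_v)$ is a finite covering of $G$. Let
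$\Gamma$ be a torsion-free subgroup of finite index in
$\bG(\mathcal O_k)$. We identify it with its image in $G$, which need not
be discrete.

The construction depends on a large parameter $R$. Constants implied by
$O(\cdot)$ are independent of $R$ and of the group elements under
discussion.

\begin{lem}\label{lem: mixing}
There is $\kappa\in(0,1)$ such that the following holds with
$\varepsilon=e^{-\kappa R}$. If $g,g'$ lie in a fixed compact subset of
$G$ and $R$ is large, then $gpa_Rp'g'\in\Gamma$ for some
$p,p'=1+O(\varepsilon)$ in $G$.
\end{lem}
\begin{proof}
The group $\Gamma$ is an irreducible lattice in the product of the
noncompact archimedean completions of $\bG$. Since $G$ is simple of real
rank $\ge2$, the flow $a_s$ on the quotient is exponentially
mixing~\cite[\S2.4]{KlM}. That is, there are $c,C,d>0$ such that
\[\Bigl|\int\psi(x)\psi'(xa_R)\,dx-\int\psi\int\psi'\Bigr|
\le Ce^{-cR}\|\psi\|_{C^d}\|\psi'\|_{C^d}\]
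for smooth compactly supported $\psi,\psi'$. Take bump functions of
integral one on the $\varepsilon$-balls about the points given by $g$ and
$g'^{-1}$. Their norms are bounded by a fixed power of $1/\varepsilon$,
so the first integral is positive if $\kappa$ is small.
\end{proof}

Put $\eta=\sqrt\varepsilon$. Fix $Y\in\fc$ on which no nonzero sum of
distinct absolute roots of $\bG$ vanishes, and let
$(c_1,c_2,c_3)=(1,1,-2)$. Choose $X_i\in\fl$, $i\in\Z/3$, with
\[X_i-\Ad(S)X_{i-1}=c_iY.\]
These equations are solvable on the $+1$-eigenspace of $\Ad(S)$ because
$\sum c_i=0$, and on the $-1$-eigenspace because $3$ is odd. By
Lemma~\ref{lem: mixing} there are elements
\[E_i=p_i\,a_R\exp(\eta X_i)\,p_i',\qquad p_i,p_i'=1+O(\varepsilon),\]
such that $\omega^iE_iS\omega^i\in\Gamma$.

Let $\Theta$ be the graph with two vertices and three edges
$\alpha_1,\alpha_2,\alpha_3$ directed from the first vertex to the
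second. A bar denotes reversal of direction. Order the outgoing edges
cyclically as $\alpha_1,\alpha_2,\alpha_3$ at the first vertex and as
$\bar\alpha_3,\bar\alpha_2,\bar\alpha_1$ at the second, and write
$\alpha^*$ for the edge following $\alpha$ in this order. The
corresponding thickening of $\Theta$ is a pair of pants with boundary
curves $\alpha_i\bar\alpha_{i-1}$. Let $F=\pi_1(\Theta)$ and let
$\tilde\Theta$ be the universal covering tree. Put $E_{\alpha_i}=E_i$ and
$E_{\bar\alpha_i}=SE_i^{-1}S$; the latter has the same form as $E_i$,
with $X_i$ replaced by $-\Ad(S)X_i$. We use the same notation for lifts
of these edges.

Assign to the directed edges of $\tilde\Theta$ elements
$x_\alpha,y_\alpha\in G$ by the rules
\[x_\alpha=y_\alpha E_\alpha,\qquad y_{\bar\alpha}=x_\alpha S,\qquad
y_{\alpha^*}=y_\alpha\omega,\]
starting from $y_\alpha=\omega^i$ for the lifts of $\alpha_i$ at a base
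vertex. The rules are consistent since $S^2=\omega^3=1$. By induction,
$y_\alpha\in\Gamma\omega^i$ for all lifts of $\alpha_i$, and
$y_\alpha\in\Gamma\omega^{-i}$ for all lifts of $\bar\alpha_i$. Hence
$y_{\gamma\alpha}=\rho_0(\gamma)y_\alpha$ defines a homomorphism
$\rho_0\co F\to\Gamma$.

An edge $\alpha$ has two successors, $\beta=\bar\alpha^*$ and
$\beta=\bar\alpha^{**}$. They satisfy $y_\beta=x_\alpha u_+$ and
$y_\beta=x_\alpha u_-$, respectively. A {\it boundary line} is a
bi-infinite path in $\tilde\Theta$ that always takes the first successor.
It has {\it type} $i$ if it covers $\alpha_i\bar\alpha_{i-1}$. Each
directed edge $\alpha$ lies on a unique boundary line, and we denote its
predecessor on that line by $\alpha^-$. Thus
$x_\alpha=x_{\alpha^-}u_+E_\alpha$.

\begin{lem}\label{lem: closing}
There are elements $f_\alpha=x_\alpha(1+O(\eta))$ of $G$, depending
$\rho_0$-equivariantly on $\alpha$, and $Y_i=\eta c_iY+O(\eta^2)$ in
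$\fc$, such that $f_{\alpha^-}^{-1}f_\alpha$ equals $a_R$ if $\alpha$
covers $\alpha_i$, and equals $a_R\exp Y_i$ if $\alpha$ covers
$\bar\alpha_{i-1}$.
\end{lem}
\begin{proof}
Let $A=u_+E_{\alpha_i}$ and $A'=u_+E_{\bar\alpha_{i-1}}$. Since
$a_{-R}u_+a_R=1+O(e^{-R})$, both have the form $p\,a_R\exp(\eta X)\,p'$
with $p,p'=1+O(\varepsilon)$, and the two values of $X$ add up to $c_iY$.

Let $P^\pm=LN^\pm$ be the opposite parabolic subgroups defined by $H$.
Near the base point of $G/P^+$ the map $a_R$ has Lipschitz constant
$O(e^{-R})$. So $A$ and $A'$ are contractions of a ball of radius
$O(\varepsilon)$ about the base point, and this ball contains points
$\zeta,\zeta'$ with $A\zeta'=\zeta$ and $A'\zeta=\zeta'$. Using inverses
we get the same in $G/P^-$. The orbit map $G\to G/P^+\times G/P^-$ is a
submersion, so there are $z,z'=1+O(\varepsilon)$ such that $z^{-1}Az'$
and $z'^{-1}A'z$ lie in $P^+\cap P^-=L$.

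An element $p\,a_R\exp(\eta X)\,p'$ as above that lies in $L$ equals
$a_R\exp(\eta X)(1+O(\varepsilon))$. Indeed, factor $p$ in $N^-LN^+$ and
move the last two factors to the right of $a_R\exp(\eta X)$; they remain
$1+O(\varepsilon)$. Then factor the new $p'$ in $N^-LN^+$, move its first
factor to the left, and use uniqueness of this factorization.

Thus $z^{-1}Az'=a_Rl$ and $z'^{-1}A'z=a_Rl'$, where $l,l'=1+O(\eta)$ lie
in $L$ and $ll'=\exp\bigl(\eta(c_iY+O(\eta))\bigr)$. As $Y$ is regular,
the adjoint action $L\times\fc\to\fl$ is a submersion at $(1,c_iY)$.
Hence there is $l''=1+O(\eta)$ in $L$ such that
$l''^{-1}ll'l''=\exp Y_i$ with $Y_i$ as required. Put
$f_\alpha=x_\alpha zl''$ for lifts of $\bar\alpha_{i-1}$, and
$f_\alpha=x_\alpha z'l^{-1}l''$ for lifts of $\alpha_i$.
\end{proof}

The {\it frames} on a boundary line $\ell$ are the elements $f_\alpha$
and $f_\alpha a_{-R/2}$ with $\alpha$ on $\ell$; the latter are
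{\it midpoint frames}. Put $H_i=2RH+Y_i$. Two frames $f,f'$ on a line of
type $i$ satisfy
\begin{equation}\label{eq: frames}
f^{-1}f'=\exp(xH_i+yY_i),\qquad x\in\tfrac14\Z,\quad |y|\le1,
\end{equation}
and $x\in\frac12\Z$ if both are midpoint frames. Here $2|x|$ is the
distance between the corresponding points of $\tilde\Theta$. A generator
of the stabilizer of the line is sent by $\rho_0$ to $f\exp(H_i)f^{-1}$.

The next argument is in the spirit of the hyper-regular elements
of~\cite{PRag}.

\begin{lem}\label{lem: units}
Let $f$ be a frame on a line of type $i$, and let
$\Lambda_i=f^{-1}\Gamma f\cap\exp\fc$. Then $\exp\fc$ is the product of
$\Lambda_i$ and a compact set.
\end{lem}
\begin{proof}
Let $g=f\exp(H_i)f^{-1}\in\Gamma$. If $\chi$ is a nonzero sum of distinct
roots, the corresponding character takes the value
$\exp\bigl(2R\chi(H)+\eta c_i\chi(Y)+O(\eta^2)\bigr)$ at $g$. Since
$\chi(H)\in\Z$ and $\chi(Y)\ne0$, this is not a twelfth root of unity
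when $R$ is large. In particular $g$ is regular, and its centralizer is a
maximal $k$-torus $\bT$ with Lie algebra $\Ad(f)\fc$ at $v$.

By Dirichlet's unit theorem for tori~\cite[\S4.5]{PlR},
$\bT(\mathcal O_k)$ is cocompact in the group of those
$x\in\bT(k\otimes\R)$ for which $|N_{k/\mathbb Q}\chi(x)|=1$ for all
$k$-characters $\chi$. It suffices to see that this group projects onto
$\bT(k_v)$. If $k$ has a second archimedean place, the norms can be
corrected there by a point of the maximal $k$-split subtorus. Otherwise
all units of $k$ are twelfth roots of unity. The sum of a Galois orbit of
roots is a $k$-character whose value at $g$ is a unit, so by the first
paragraph all these sums are zero. They span the $k$-characters over
$\mathbb Q$, so $\bT$ has no nontrivial $k$-characters.
\end{proof}

The group $\Lambda_i$ does not depend on the choice of $f$. We now pick a
large vertical element in it.

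\begin{lem}\label{lem: vertical}
There is $t_i\in\Lambda_i$ such that, for each sign, each $x\in\R$ and
$|y|\le1$, the matrix $D=t_i^{\pm1}\exp(xH_i+yY_i)$ has the following
form. There are $q\in\K^\times$, a subset $J\subset I_\pm$ which is a
single index or one of the pairs $\{1,m\}$, $\{5,m\}$, and numbers
$d_\mu\in[e^{-11R},1]$, $\mu\in J$, with maximum $1$, such that:

{\rm(a)} for $\mu\in J$, the only nonzero entry in row $\mu$ of $q^{-1}D$
is the diagonal one, and it equals $d_\mu(1+O(\eta))$;

{\rm(b)} the other rows of $q^{-1}D$ are $O(e^{-5R})$;

{\rm(c)} if $J$ is a pair and $x\in\frac12\Z$, then the ratio of the two
numbers $d_\mu$ is an integer power of $e^R$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem: units}, $\Lambda_i$ contains elements $\exp V_i$ with
$V_i-sV\in\fc$ bounded and $s$ arbitrarily large. Evaluate the real part
of each weight of $\fc$ on the pair $(H_i/2R,V_i/s)$. For large $s$ the
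weights of $e_1,e_2,e_4,e_5$ give points within $1/100$ of $(1,0)$,
$(0,1)$, $(0,-1)$, $(-1,0)$, and the weights of $W$ give points within
$1/100$ of the origin. Fix such an $s$. As $x$ increases, the eigenvalue
of largest modulus of $\exp(\pm V_i+xH_i)$ belongs in turn to the indices
$5,m,1$ of $I_\pm$. So for each sign there are two values $x_*$ at which
a tie occurs. At such a value the two tied diagonal entries are
$\lambda\epsilon$ and $\lambda\epsilon'$, where $\lambda>0$ and
$|\epsilon|=|\epsilon'|=1$, and all other eigenvalues have modulus less
than $\lambda$.

By recurrence in a compact group, there are arbitrarily large integers
$j$ such that, for all four ties, $jx_*$ is within $\eta/R$ of an integer
$j_*$, and $\epsilon^j,\epsilon'^j$ are within $\eta$ of $1$. Put
$t_i=\exp(jV_i)$. The ties for $t_i^{\pm1}\exp(xH_i)$ occur at $x=jx_*$.
The factor $\exp(yY_i)=1+O(\eta)$ does not affect the claim, so let
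$y=0$.

Suppose $|x-jx_*|\le5$ for some tie, and let $J$ be the tied pair. The
entries of $D$ indexed by $J$ agree with those of
$\lambda^ja_{2R(x-j_*)}$ up to factors $1+O(\eta)$. This gives (a) and
(c). The remaining entries are smaller by a factor exponential in $j$,
which gives (b) for large $j$.

Otherwise let $J$ be the dominating index and $q$ its entry. On the
interval where this index dominates, the difference between $\log|q|$ and
the logarithm of the modulus of any other eigenvalue is a nonnegative
affine function of $x$. If it vanishes at an endpoint, its slope is at
least $R$ in absolute value, so it is at least $5R$ at $x$. If not, it is
at least a fixed positive multiple of $j$ on the whole interval. The
weights of $W$ are of the second kind, and $\fc$ acts semisimply on $W$.
So (b) holds for large $j$.
\end{proof}

For a boundary line $\ell$ of type $i$ put $t_\ell=ft_if^{-1}\in\Gamma$,
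where $f$ is any frame on $\ell$. Then
$t_{\gamma\ell}=\rho_0(\gamma)t_\ell\rho_0(\gamma)^{-1}$ for
$\gamma\in F$. Choose a line $\ell^i$ of each type, and a generator
$w_i\in F$ of its stabilizer.

The closed surface of genus two is the double of the pair of pants. So
its fundamental group $\pi$ is that of a graph of groups with two vertex
groups $F$ and three edges $s_1,s_2,s_3$, where $s_i$ identifies the two
copies of $w_i$. Since $t_{\ell^i}$ commutes with $\rho_0(w_i)$, we get a
homomorphism
\[\rho\co\pi\to\Gamma\]
by using $\rho_0$ on both vertex groups and sending $s_i$ to
$t_{\ell^i}$.

\section{Relative position of boundary lines}
Two distinct boundary lines either are disjoint, or share exactly one
edge, which they traverse in opposite directions.

\begin{lem}\label{lem: position}
To each ordered pair of distinct boundary lines $\ell,\ell'$, at distance
$b$ in $\tilde\Theta$, one can assign equivariantly frames $f$ on $\ell$
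and $f'$ on $\ell'$ so that $f^{-1}f'=qg$, where $q\in\K^\times$,
$\|g\|=O(1)$, $e^b=O(\gap g)$, and each entry of the mixed blocks of $g$
is $1+O(\eta)$ times the corresponding entry of $Q_\delta$. If $b\ge1$,
then $\delta=1$. If $b=0$, then $\delta=e^{-R/2}$ and $f,f'$ are midpoint
frames.
\end{lem}
\begin{proof}
Let $b=0$, with $\alpha$ on $\ell$ and $\beta=\bar\alpha$ on $\ell'$. The
rules defining $x_\alpha$ give $x_{\alpha^-}^{-1}x_\beta=u_+S$ and
$x_\alpha^{-1}x_{\beta^-}=Su_+^{-1}=u_-S$. Put $f=f_\alpha a_{-R/2}$,
$f'=f_\beta a_{-R/2}$ and $q=1$. Lemma~\ref{lem: closing} gives two
expressions for $g$, one from each end of the common edge:
\[g=a_{-R/2}\,(u_+S+O(\eta))\,a_{-R/2}
=a_{R/2}\,(u_-S+O(\eta))\,a_{R/2}.\]
Let $h_\mu$ be the diagonal entries of $H$. To estimate $g_{\mu\nu}$ use
the first expression if $h_\mu+h_\nu\ge0$, and the second otherwise. We
get
\[g_{\mu\nu}=\delta^{|h_\mu+h_\nu|}
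\bigl((u_\pm S)_{\mu\nu}+O(\eta)\bigr),\qquad\delta=e^{-R/2}.\]
So $\|g\|=O(1)$. By Lemma~\ref{lem: table}, within a mixed block the
entry $(u_\pm S)_{\mu\nu}$ that occurs here is the corresponding entry of
$Q_1$. It is at least $1$, so the error is a relative one, as claimed.

Let $b\ge1$, and let $\beta_1,\dots,\beta_b$ be the shortest path from
$\ell$ to $\ell'$. Let $\alpha$ and $\alpha'$ be the edges of $\ell$ and
$\ell'$ that terminate at the two ends of this path. Then $\beta_1$ and
$\bar\beta_b$ are the second successors of $\alpha$ and $\alpha'$, so
\[x_\alpha^{-1}x_{\alpha'}=
(\tau_1E_{\beta_1})\cdots(\tau_bE_{\beta_b})\,u_+S,\qquad
\tau_1=u_-,\quad\tau_j\in\{u_+,u_-\}.\]
We have $e^{-R}\tau_jE_{\beta_j}=(\tau_je_1)e_1^T+O(\eta)$ and
$e_1^T\tau_je_1=1$. Put $f=f_\alpha$ and $f'=f_{\alpha'}$.
Lemma~\ref{lem: product} gives the bound on the gap, and
\[f^{-1}f'=q\bigl((u_-e_1)(e_1^Tu_+S)+O(\eta)\bigr).\]
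Both $u_-e_1$ and $e_1^Tu_+S$ have entries $1,\sqrt2,1$ on $I_\pm$, so
the mixed blocks of their product equal $Q_1$.
\end{proof}

\section{Faithfulness}
\label{sec: faith}
Write $|\gamma|_\infty$ for the stable word length of $\gamma\in\pi$.

\begin{thm}\label{thm: standard}
If $R$ is large, then there is $c>0$ such that
\[\lim_{j\to\infty}\frac1j\log\gap\rho(\gamma^j)\ge c\,|\gamma|_\infty
\qquad\text{for all }\gamma\in\pi.\]
In particular, $\rho\co\pi\to\Gamma$ is injective.
\end{thm}

The limit is the logarithm of the ratio of the moduli of two consecutive
eigenvalues of $\rho(\gamma)$, viewed as a real linear map, namely those
numbered $\dim_\R\K$ and $\dim_\R\K+1$. By~\cite{KP}, a representation of
a word hyperbolic group with such a uniform eigenvalue gap is Anosov.
Hence $\rho$ is also a quasi-isometric embedding into $G$.

If $\gamma$ is conjugate into a vertex group, then $\rho(\gamma)$ is
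conjugate to the product of the matrices $u_\pm E_\beta$ along a closed
geodesic of $\Theta$, and the inequality follows from
Lemma~\ref{lem: product} as above. Otherwise, after conjugation,
\[\gamma=s_{i_1}\gamma_1s_{i_2}^{-1}\gamma_2\cdots s_{i_N}^{-1}\gamma_N,\]
where $N\ge2$ is even, $\gamma_j\in F$, and
$\gamma_j\notin\langle w_{i_j}\rangle$ whenever $i_j=i_{j+1}$. We extend
these sequences periodically. Consecutive lines in the sequence
$\ell_j=\gamma_1\cdots\gamma_{j-1}\ell^{i_j}$ are distinct, and
\[\rho(\gamma)=t_{\ell_1}t_{\ell_2}^{-1}\cdots t_{\ell_N}^{-1}\,
\rho_0(\gamma_1\cdots\gamma_N).\]
Let $f_j$ and $f'_{j+1}$ be the frames assigned to $(\ell_j,\ell_{j+1})$
by Lemma~\ref{lem: position}, and define $f_1'$ by
$f'_{N+1}=\rho_0(\gamma_1\cdots\gamma_N)f'_1$. Then $\rho(\gamma)$ is
conjugate by $f_1'$ to
\[Z=D_1g_1D_2g_2\cdots D_Ng_N,\qquad
D_j=t_{i_j}^{\pm1}f_j'^{-1}f_j,\quad g_j=f_j^{-1}f'_{j+1},\]
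where the signs alternate.

Let $x_j$ be the number given by (\ref{eq: frames}) for
$f_j'^{-1}f_j$. Let $J_j$ and $d_{j,\mu}$ be given by
Lemma~\ref{lem: vertical} for $D_j$, and let $b_j$ and $\delta_j$ be
given by Lemma~\ref{lem: position} for $g_j$. Because the signs
alternate, the rows $J_j$ and the columns $J_{j+1}$ lie in a mixed block.
Let $B_j$ be the matrix with these rows and columns and with the positive
entries $d_{j,\mu}(Q_{\delta_j})_{\mu\nu}$. Put $n_0=\lceil R^2\rceil$.

\begin{lem}\label{lem: shear}
The product of any $n_0$ consecutive matrices $B_j$ either has rank one,
or is a $2\times2$ matrix $P$ with $|\det P|=O(1/R)\,P_{12}P_{21}$. Here
the index $m$ is listed second in each pair.
\end{lem}
\begin{proof}
Assume that the product has rank two. Then every factor is a $2\times2$
matrix of rank two. Since $Q_1$ has rank one, all the $\delta_j$ involved
equal $\delta=e^{-R/2}$. The submatrix of $Q_\delta$ with rows and
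columns $\{1,m\}$ is singular, and so is the one with rows and columns
$\{5,m\}$. So the pairs $J_j$ alternate between these two kinds. In both
cases the relevant submatrix of $Q_\delta$ is
\[\begin{pmatrix}1&\sqrt2\,\delta\\ \sqrt2\,\delta&2\end{pmatrix}
=\diag(1,\sqrt2)\,M\,\diag(1,\sqrt2),\qquad
M=\begin{pmatrix}1&\delta\\ \delta&1\end{pmatrix}.\]
All frames between the factors are midpoint frames, so
Lemma~\ref{lem: vertical}(c) applies there. The ratio
$\det P/(P_{12}P_{21})$ does not change if $P$ is multiplied on either
side by a positive diagonal matrix. Hence we may assume that
\[P=M\diag(1,z_1)M\cdots\diag(1,z_{n_0-1})M,\qquad z_j\in2e^{R\Z}.\]
Put $\lambda_j=z_1\cdots z_j$ for $0\le j<n_0$, and
$\lambda=\lambda_{n_0-1}$. Then $0<\det P\le\lambda$. Keeping only the
terms linear in $\delta$, we get $P_{21}\ge\delta\sum\lambda_j$ and
$P_{12}\ge\delta\lambda\sum\lambda_j^{-1}$. Therefore
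\[\frac{P_{12}P_{21}}{\det P}\ge e^{-R}\sum_{i,j}\frac{\lambda_i}{\lambda_j}.\]
Any $\lceil2R\rceil+1$ consecutive indices include $i,j$ with
$\lambda_i/\lambda_j\ge e^R/2$. Indeed, if some $z_j$ in this range
differs from $2$, two adjacent indices will do; otherwise take the two
extreme ones, as $2^{2R}>e^R$. There are at least $R/3$ disjoint ranges
of this length, so the right hand side is at least $R/6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: standard}]
Replacing $\gamma$ by a power, we assume that $n_0$ divides $N$. Collect
the scalars of Lemmas~\ref{lem: vertical} and~\ref{lem: position} on the
left, and call their product $q$. Then $Z=qZ_1\cdots Z_N$, where
\[(Z_j)_{\mu\nu}=\begin{cases}
(B_j)_{\mu\nu}(1+O(\eta))&\text{if }\mu\in J_j,\ \nu\in J_{j+1},\\
O(d_{j,\mu})&\text{if }\mu\in J_j,\ \nu\notin J_{j+1},\\
O(e^{-5R})&\text{if }\mu\notin J_j.\end{cases}\]
We rescale these matrices to make them almost stochastic. Let $r_{N+1}$
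be the vector of ones indexed by $J_{N+1}$, and let $r_j=B_jr_{j+1}$. The
entries of $Q_{\delta_j}$ lie in $[e^{-R},2]$, so
\[r_{j,\mu}\ge d_{j,\mu}e^{-R}\|r_{j+1}\|,\qquad
e^{-R}\|r_{j+1}\|\le\|r_j\|\le4\|r_{j+1}\|.\]
Let $U_j$ be the diagonal $n\times n$ matrix with entries $r_{j,\mu}$ for
$\mu\in J_j$, and $e^{-2R}\|r_j\|$ elsewhere. Its condition number is at
most $4e^{12R}$. The estimates above give
\[U_j^{-1}Z_jU_{j+1}=\Pi_j+O(\eta),\]
where $\Pi_j$ has entries $(B_j)_{\mu\nu}r_{j+1,\nu}/r_{j,\mu}$ on
$J_j\times J_{j+1}$ and zeros elsewhere. In fact, the errors in the three
cases are $O(\eta)$, $O(e^{-R})$ and $O(e^{-2R})$. The rows of $\Pi_j$
indexed by $J_j$ are probability vectors, so $\|\Pi_j\|=1$.

Divide the product into $N/n_0$ groups of $n_0$ factors. The product of
the $\Pi_j$ in one group differs from the product of the $B_j$ by
positive diagonal factors. Its nonzero rows are probability vectors, and
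by Lemma~\ref{lem: shear} they agree up to $O(1/R)$: the determinant of a
stochastic $2\times2$ matrix is the difference of the entries in its
first column. The accumulated error in a group is
$O(n_0\eta)=O(1/R)$. Thus
\[U_1^{-1}Z_1\cdots Z_NU_{N+1}=N_1\cdots N_{N/n_0},\qquad
N_i=\xi_i\pi_i+O(1/R).\]
Here $\xi_i$ is the indicator column of the set $J$ at the left end of
the group, and $\pi_i$ is a probability row supported on the set $J$ at
its right end. In particular $\pi_i\xi_{i+1}=1$, and
Lemma~\ref{lem: product} applies if $R$ is large.

From now on $R$ and the $t_i$ are fixed, and the constants $C_1,C_2,\dots$
may depend on them, but not on $\gamma$. Lemma~\ref{lem: product} gives
\begin{equation}\label{eq: first}
\log\gap Z\ge N/n_0-C_1.
\end{equation}
It also bounds the norm of the product from below. Since
$\|r_1\|\ge e^{-RN}$, and the norms of $D_j$ and $g_j$ are at most a
constant times their scalar factors, we get
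$\sigma_1(Z)\ge C_2^{-N}\prod\sigma_1(D_j)\sigma_1(g_j)$.
Submultiplicativity of $\sigma_1\sigma_2$ now yields
\[\gap Z\ge C_2^{-2N}\prod_j\gap(D_j)\gap(g_j).\]
Up to constant factors, $\gap(g_j)$ is at least $e^{b_j}$ by
Lemma~\ref{lem: position}, and $\gap(D_j)$ is at least $e^{|x_j|}$
because $H_i=2RH+O(\eta)$. Hence
\begin{equation}\label{eq: second}
\log\gap Z\ge\sum_j(b_j+|x_j|)-C_3N.
\end{equation}
Adding $n_0(C_3+1)$ times (\ref{eq: first}) to (\ref{eq: second}), we get
\[C_4\log\gap Z\ge\sum_j(1+b_j+|x_j|)-C_5.\]
The class of $\gamma$ is represented by a loop that crosses from one pair
of pants to the other $N$ times, and runs along paths of total length
$\sum(b_j+2|x_j|)$ in the two copies of $\Theta$. So the last sum is at
least a fixed positive multiple of $|\gamma|_\infty$. It remains to apply
the inequality to the powers of $Z$ and pass to the limit.
\end{pro of}

\section{The remaining groups}
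By the Margulis arithmeticity theorem, a lattice as in
Theorem~\ref{main thm} is commensurable, modulo finite central subgroups,
with $\bG(\mathcal O_k)$. Here $\bG$ is simply connected and absolutely
almost simple over a number field $k$, and for some archimedean place $v$
the group $\bG(k_v)$ is locally isomorphic to the given factor.

If this factor is locally isomorphic to a standard group, we are done by
Theorem~\ref{thm: standard}. This covers $\mathrm{SL}_4(\R)$,
$\mathrm{SL}_4(\C)$, $\mathrm{SU}(2,2)$, $\mathrm{Sp}_4(\R)$,
$\mathrm{Sp}_4(\C)$ and $\mathrm{SO}^*(8)$, which are locally isomorphic
to standard orthogonal groups. By the classification of simple Lie
groups, the factors left to consider are
\[\mathrm{Sp}_{2n}(\R),\ \mathrm{Sp}_{2n}(\C)\ \ (n\ge3),\qquad
\mathrm{Sp}(2,2),\qquad\mathrm{SL}_4(\mathbb H),\]
and the real and complex forms of $F_4,E_6,E_7,E_8$ of real rank $\ge2$,
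other than $E_{6(-26)}$.

\begin{thm}\label{thm: subgroup}
In each of these cases there are a finite extension $E$ of $k$, a simply
connected absolutely almost simple $E$-group $\bH$ which is locally
isomorphic to a standard group at some archimedean place, and a
$k$-homomorphism $\mathrm{Res}_{E/k}\bH\to\bG$ with finite kernel.
\end{thm}

This finishes the proof of Theorem~\ref{main thm}. Indeed, a finite index
subgroup of $\bH(\mathcal O_E)$ embeds in the lattice, and
Theorem~\ref{thm: standard} applies to it. The resulting surface group is
quasi-isometrically embedded in a semisimple subgroup of $\mathcal G$,
hence in $\mathcal G$, hence in the lattice.

\begin{proof}
{\it Type $C$.} Here $\bG$ is the unitary group of a diagonal hermitian
form, with coefficients in $k$, over a quaternion $k$-algebra. If the
algebra splits at $v$, a subform of rank two gives a subgroup that
becomes $\mathrm{Sp}_4(k_v)$ at $v$. If $\bG(k_v)=\mathrm{Sp}(2,2)$, the
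same diagonal form over a quadratic subfield of the algebra gives a
subgroup that becomes $\mathrm{SU}(2,2)$.

{\it The case of $\mathrm{SL}_4(\mathbb H)$.} Write
$\bG=\mathrm{SU}(A,\tau)$, where $A$ has degree $8$ over a quadratic
\'etale $k$-algebra $k'$ and $\tau$ is a unitary involution. Let
$\mathcal S$ be a finite set of places containing the archimedean ones,
those where $\bG$ is not quasi-split, and a finite place split in $k'$.
By weak approximation there are fields $k\subset E\subset E'$, with
$[E:k]=2$ and $[E':k]=8$, that behave as follows at $w\in\mathcal S$. If
$w$ does not split in $k'$, it splits completely in $E'$. If $w$ is
finite and splits in $k'$, it is inert in $E'$. If $w$ is real and splits
in $k'$, as $v$ does, it becomes complex in $E$.

At every place $w$ the algebra $E'\otimes k_w$ embeds in the
$\tau$-symmetric elements of $A\otimes k_w$, generating with the center a
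maximal commutative subalgebra. For $w\in\mathcal S$ not split in $k'$,
this is diagonalization of a hermitian form. For the other
$w\in\mathcal S$, it holds because $E'\otimes k_w$ is a field of degree
$8$ over a nonarchimedean field, or a product of copies of $\C$. For
$w\notin\mathcal S$ it holds because $\bG$ is quasi-split at $w$.

If $k'=k\times k$, a global embedding exists by the
Albert--Brauer--Hasse--Noether theorem. Otherwise $E'\otimes k'$ is a
field, and we use~\cite[Theorem 4.1]{PRap}: embeddings of a field with
involution as a maximal subfield of an algebra with unitary involution
satisfy the local-global principle. The centralizer $A'$ of $E$ in $A$
has degree $4$ over $E\otimes k'$, and $\bH=\mathrm{SU}(A',\tau)$ becomes
$\mathrm{SL}_4(\C)$ at the place of $E$ above $v$.

{\it Exceptional types.} We find a subgroup of type $D_4$ with $E=k$. Let
$\Phi$ be the absolute root system. If $\Phi\ne E_6$, let $\Psi$ be a
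subsystem of type $D_4$ consisting of long roots, and let
$\Omega=\{\pm1\}$.

If $\Phi=E_6$, let $\varsigma$ be a Coxeter element of a subsystem
$3A_2$; it has order three and no nonzero fixed vector. Choose roots
$\beta,\beta'$ such that $\beta'$ neither lies in nor is orthogonal to
the plane of $\beta,\varsigma\beta$. The roots in the span of
$\beta,\varsigma\beta,\beta',\varsigma\beta'$ form an irreducible
$\varsigma$-stable subsystem $\Psi$ of rank four. It has type $D_4$,
since every automorphism of $A_4$ of order three has a fixed vector. Let
$\iota$ be the longest element of the Weyl group of $\Psi$. It is $-1$ on
the span of $\Psi$, and it fixes no root of $\Phi$. Put
$\Omega=\langle\varsigma\rangle\times\langle\iota\rangle\times\{\pm1\}$.
In all cases $\Omega$ preserves $\Psi$.

Let $\bG_0$ be the quasi-split inner form of $\bG$, with center
$\mathbf Z$. The group $\bG$ is given by a class in
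$H^1(k,\bG_0/\mathbf Z)$; let $\partial\in H^2(k,\mathbf Z)$ be its
coboundary. Let $\mathcal S$ be a nonempty finite set of finite places
containing those where $\partial\ne0$. Choosing quadratic and cubic
characters with prescribed local behavior, we get a homomorphism
$\mathrm{Gal}(\bar k/k)\to\Omega$ with three properties. It induces the
action on the Dynkin diagram of $\bG_0$. The decomposition groups at
$\mathcal S$ have no nonzero fixed vector. Each complex conjugation maps
to $-1$, or to $\iota$ if $\bG$ has inner type $E_6$ at that place. By
the theorem of Gille and Raghunathan~\cite{Gil, Rag}, any Galois action
on $\Phi$ with the first property comes from a maximal $k$-torus $\bT$ of
the quasi-split group. This torus is anisotropic at $\mathcal S$, and it
has no real roots at any real place.

We use the following facts, where $w$ runs over the real places; see
\cite[Lemma 10.2]{Kot} for the first and \cite[Chapter 6]{PlR} for the
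others.

(1) A maximal torus without real roots in a connected reductive real
group induces a surjection on $H^1$.

(2) The group $H^2$ of an anisotropic torus over a nonarchimedean local
field is zero. If a $k$-torus is anisotropic at some place, a locally
trivial class in its $H^2$ is trivial.

(3) The map $H^1(k,\bT)\to\prod_wH^1(k_w,\bT)$ is onto.

(4) For a simply connected semisimple group $\bG_1$, the map
$H^1(k,\bG_1)\to\prod_wH^1(k_w,\bG_1)$ is bijective.

By (1) applied to $\bT/\mathbf Z$, and by (2), the image of $\partial$ in
$H^2(k,\bT)$ is zero. So $\partial$ is the coboundary of a class in
$H^1(k,\bT/\mathbf Z)$. Twisting $\bG_0$ by this class gives a group
$\bG_1\supset\bT$ such that $\bG$ is the twist of $\bG_1$ by a class in
$H^1(k,\bG_1)$. By (1), (3) and (4), the latter class comes from
$H^1(k,\bT)$. Hence $\bT$ embeds in $\bG$ with the same Galois action on
the roots, and $\Psi$ defines a $k$-subgroup of $\bG$ of type $D_4$. Let
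$\bH$ be its simply connected covering. It remains to ensure that
$\bH(k_v)$ has real rank $\ge2$, because all such forms of $D_4$ are
locally isomorphic to standard groups.

If $v$ is complex, there is nothing to prove. If $\bG(k_v)$ is the split
real form of $E_6$, its maximal compact subalgebra is
$\mathfrak{sp}(4)$. It does not contain $\mathfrak{so}(7)$, which has no
nontrivial symplectic representation of dimension $8$. So $\bH(k_v)$ is
neither $\mathrm{Spin}(8)$ nor $\mathrm{Spin}(7,1)$.

In all other cases $\bT(k_v)$ is compact, and the real rank of $\bG(k_v)$
is the largest number of strongly orthogonal noncompact
roots~\cite[VI.7]{Kna}. Hence there are two orthogonal noncompact long
roots; for $F_4$ note that the rank is four and no two short roots are
strongly orthogonal. An element of the Weyl group moves both roots into
$\Psi$. Indeed, in type $F_4$ all long roots lie in $\Psi$, and in type
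$E$ the Weyl group is transitive on pairs of orthogonal roots.

If $g\in\bG(\C)$ normalizes $\bT$, then $g^{-1}\bar g$ defines a class in
$H^1(k_v,\bT)$ that is trivial in $H^1(k_v,\bG)$, and twisting by it
moves the set of noncompact roots by the Weyl group element $g^{-1}$. By
(3) this class extends to a class in $H^1(k,\bT)$ that is trivial at the
other real places, and by (4) twisting by the latter does not change
$\bG$. So we may choose the embedding of $\bT$ so that $\Psi$ contains
two orthogonal noncompact roots. Then $\bH(k_v)$ has real rank $\ge2$.
\end{proof}

\end{document}
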